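\documentclass[leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\swapnumbers
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\op}{\operatorname}
\newcommand{\F}{\mathbb F}
\newcommand{\SL}{\op{SL}}
\newcommand{\Fr}{\op{Fr}}
\newcommand{\ev}{\op{ev}}
\newcommand{\bK}{\mathbf K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\fF}{\mathfrak F}

\title{Local--global compatibility modulo $p$ for $\SL_2$\\ over function fields of characteristic $p$}
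\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A generating series of Hecke operators is defined on the modules of level $2q-2$ of the loop group of $\SL_2$ in odd characteristic $p$. It is shown that a nonzero eigenvalue $\varphi$ of this series belongs to at most one simple module. This yields a purely local family of smooth mod $p$ representations $\pi(\varphi)$ of $\SL_2(\F_q((t)))$, whose parameters are inverses of Frobenius splittings of the punctured disc.

For a class of Hecke eigenvalues called \emph{regular}, on an arbitrary curve over $\F_q$, the whole eigenspace in the Drinfeld cusp forms of infinite level at a point $x$ is proved to be a sum of copies of $\pi(\varphi_x)$. Here $\varphi_x$ is the expansion at $x$ of the square Hasse invariant. This settles the equal characteristic analogue of the locality problem of the mod $p$ Langlands program for these eigenvalues.
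\end{abstract}

\tableofcontents

\section{Introduction}

The aim of this article is to describe, in local terms, the representations of $G=\SL_2(F)$, $F=\F_q((t))$, that occur as Hecke eigenspaces in automorphic forms with coefficients in $k=\overline{\F}_q$.

Let us recall how the problem arises. Every nonzero smooth mod $p$ representation of a reductive group over a local field has nonzero invariants under a pro-$p$-Iwahori subgroup. These invariants are a module over the pro-$p$-Iwahori Hecke algebra, whose center is described by the Bernstein presentation \cite{Vig,Sch}. One would like to use central characters as Langlands parameters. However, the functor of invariants is in general not an equivalence \cite{Koz}, and beyond the case of $\mathbb Q_p$ the Hecke algebra does not single out the representations of arithmetic interest.

These are therefore defined globally, as eigenspaces in the cohomology of a tower of modular varieties. The \emph{locality problem} asks whether such an eigenspace depends, up to multiplicity, only on the local parameter. For $\op{GL}_2(\mathbb Q_p)$ this is part of Emerton's local--global compatibility theorem \cite{Eme}. For $\op{GL}_2$ over other $p$-adic fields, the recent article \cite{BHH} reports that the answer is not known for a single eigenspace. In equal characteristic, B\"ockle attached Hecke characters to Drinfeld eigenforms \cite{Boc}, and Hattori studied ordinary forms in the tower $\Gamma_1(t^n)$ \cite{Hat}. Neither describes the representation of $G$.

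Our local result concerns the loop group $\cG$ of $\SL_2$. A $\cG$-module of level $2q-2$ is in particular a smooth representation of $G$, and it carries a canonical series of operators $S(z)$.

\begin{thmA}[\ref{thm:local}, \ref{prop:split}]
Let $0\ne\varphi\in k((z))$. The category of $\cG$-modules on which $S(z)=\varphi$ is either zero, or semisimple with a single simple object $\Pi(\varphi)$. In the second case $\Pi(\varphi)$ has an explicit monomial basis, and $\varphi^{-1}(dz)^{1-q}$ is a Frobenius splitting.
\end{thmA}

Let $\pi(\varphi)$ be the restriction of $\Pi(\varphi)$ to $G$. Now let $X$ be any curve over $\F_q$, with a rational point $x$ whose local field is $F$. Let $\cA$ be the space of Drinfeld cusp forms of infinite level at $x$ and fixed tame weights elsewhere. A system $\lambda$ of Hecke eigenvalues is \emph{regular} if it has large degree as a polynomial function, and if its square Hasse invariant $\varphi$, a rational section of $\omega_X^{q-1}$, has no zeros of high order (Definition \ref{def:regular}).

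\begin{thmB}[\ref{thm:main}]
If $\lambda$ is regular, then $\cA[\lambda]\simeq\pi(\varphi_x)^{\oplus n}$ for some finite $n\ge1$.
\end{thmB}

For example, let $p\ge5$. The universal elliptic curves over the modular curves $X(N)$, $3\le N\mid q-1$, give regular eigenvalues on curves of different genera. At a cusp, all their eigenspaces are sums of copies of one and the same representation. On the projective line the theorem applies to all eigenvalues of small tame weight, and these realize every pole order $0<r\le q-1$ of $\varphi_x$. The Steinberg case is $r=q-1$.

The results have limits. We treat $\SL_2$, odd $p$ and ramification at rational points, and we prove nothing over $p$-adic fields. Regularity forces ramification at $x$; at unramified points we only get an embedding (Remark \ref{rmk:unram}). We do not decide whether every Frobenius splitting is a parameter, nor whether $\pi(\varphi)$ determines $\varphi$.

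Let us explain the method. On pro-$p$-Iwahori invariants, the Bernstein element attached to a contracting translation acts by
\[ U=\sum_{a,b\in\F_q}\begin{pmatrix}1&a+bt\\0&1\end{pmatrix}\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix}. \]
We replace $t$ by $t-z$ in the second matrix, and replace the sum over $\F_q^2$ by the integral over the Frobenius kernel. The resulting operator $U(z)$ computes $S(z)$, and a single eigenvalue becomes a whole Laurent series. This is enough information to determine a module.

To use this globally, we must show that automorphic forms are algebraic functions on the moduli of bundles. The kernel of a Hecke operator is the sum of a polynomial over a vector space $\op{Hom}(E',E(mx))$. For regular eigenvalues the polynomial can be chosen to have the critical degree in the Chevalley--Warning theorem. The sum is then one coefficient of the polynomial, and this coefficient is a theta function. The same coefficient computes the integral over a Frobenius neighbourhood, which lets us pass to infinite level.

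The article has two parts. The first is local. After the definitions in \ref{sub:basic}, the series $S(z)$ is constructed in \ref{sub:series}, and Theorem A is proved in \ref{sub:local} and \ref{sub:split}. The second part begins with regular eigenvalues (\ref{sub:forms}) and their examples (\ref{sub:ex}). Theta functions are studied in \ref{sub:theta} and \ref{sub:moduli}, and the kernel in \ref{sub:kernel}. Section \ref{sub:inj} proves injectivity over the maximal compact subgroup, and \ref{sub:rigid} compares eigenvectors of $S(z)$ with classical eigenvectors. These results are combined in \ref{sub:main}.

We close with the sources of the ideas. The level $2q-2$ is critical modulo $p$. The closest local precedent is Mathieu's character formula for the affine Steinberg weight \cite{Mat}, interpreted through baby Wakimoto modules in \cite{AW}; for centers at other levels see \cite{DL}. Theorem A is analogous to a theorem of Frenkel--Gaitsgory in characteristic zero \cite{FG}, and its basis is of the semi-infinite kind introduced in \cite{FS}. Hecke operators on theta functions imitate those on half-densities in \cite{BD,EFK}. The square Hasse invariant comes from Mochizuki's theory of indigenous bundles \cite{Moc}, where relations with the Cartier operator similar to \ref{prop:split} are known \cite{Hos}. The use of the Lang map in \ref{lem:lang} follows \cite{BNP}.

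\section{Loop group modules and Bernstein operators}

\subsection{Basic definitions and Frobenius integrals}\label{sub:basic}

Throughout, $q$ is a power of an odd prime $p$, and $\kappa=2q-2$. Geometric objects are defined over $\F_q$ and considered over $k$. We write $\Fr$ for the $k$-linear $q$-Frobenius and $\mathbf H^\flat$ for its kernel on a group scheme $\mathbf H$. The symbol $[z^m]h$ denotes the coefficient of $z^m$ in $h$.

Let $\bK$ be the group scheme $A\mapsto\SL_2(A[[t]])$, with congruence subgroups $\bK_n$, and let $K=\bK(\F_q)$. We use the following facts \cite[II.3, II.10]{Jan}. The simple $\bK$-modules are the self-dual $\SL_2$-modules $L(a)$, $a\ge0$. Those with $a\le q-1$ are called \emph{restricted}; they are the simple modules of $\bK^\flat$ and also those of $K$. For $a\le q-1$ one has $L(a+qb)=L(a)\otimes\Fr^*L(b)$. Each $L(a)$ extends to a polynomial representation of degree $a$ of the $2\times2$ matrices. The module $L(q-1)=\op{Sym}^{q-1}$ is projective over $\SL_2^\flat$.

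\begin{definition}
Let $\cG$ be the determinant central extension of $A\mapsto\SL_2(A((t)))$ by $\mathbb G_m$, which acts with weight one on sections of the ample generator $\delta$ of the Picard group of the affine Grassmannian. A \textbf{$\cG$-module} is a $k$-vector space $M$ with functorial $A$-linear actions of $\cG(A)$ on $M\otimes A$, such that every vector is fixed by some $\bK_n$ and $\mathbb G_m$ acts with weight $\kappa$.
\end{definition}

Since $\F_q^\times$ acts trivially, $M$ is a smooth representation of $G$. The ind-scheme $\cG$ is reduced \cite[Thm.~0.2]{PR}, so submodules and morphisms can be tested on $\cG(k)$.

\begin{notation}
Let $u^\pm$ be the upper and lower root subgroups, which lift canonically to $\cG$, as does $\bK$. Let $\alpha(c)=\op{diag}(c,c^{-1})$. \emph{Weights} refer to the constant torus $\alpha(k^\times)$. The element $\alpha(t)\in G$ lowers weights by $2\kappa$. Write
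\[ u^+(ct^m)=\sum_{l\ge0}c^le_m^{(l)},\qquad D_m=\bigoplus_{l<q}k\,e_m^{(l)},\qquad \varepsilon_m=e_m^{(q-1)},\qquad D_{<j}=\bigotimes_{m<j}D_m. \]
Thus $D_m$ is a local Hopf algebra with integral $\varepsilon_m$. A superscript $+$ denotes the augmentation ideal. Call $n\in A((t))$ \emph{infinitesimal} if the $q$-th power of each coefficient vanishes. Let $M_j$ be the subspace fixed by $u^+(n)$ for all infinitesimal $n\in t^jA[[t]]$. Then $M=\bigcup_jM_j$ and $\alpha(t)M_j=M_{j+2}$.
\end{notation}

\begin{definition}
Let $Z\to B$ be smooth with a section, and let $u_1,\dots,u_d$ be relative coordinates vanishing along it. The \textbf{Frobenius integral} of a section of $\omega_{Z/B}^{1-q}$ is
\[ \int h\,(du_1\cdots du_d)^{1-q}=[u_1^{q-1}\cdots u_d^{q-1}]\,h. \]
\end{definition}

This is the value along the section of the Cartier operator $\Fr_*\omega^{1-q}\to\cO$. It is independent of the coordinates, can be computed in stages, and depends only on the restriction to the \emph{Frobenius neighbourhood} $u_i^q=0$. If $Z\to B$ is proper with connected fibres, the integral of a global section is independent of the chosen section of $Z\to B$.

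The $(q-1)$-th power of a line bundle is canonically trivial at rational points. This gives a meaning to the sum below.

\begin{lemma}\label{lem:trace}
Let $Z/\F_q$ be smooth, projective and geometrically rational of dimension $d$. For $\eta\in H^0(Z_k,\omega^{1-q})$ one has $\sum_{b\in Z(\F_q)}\eta(b)=(-1)^d\int\eta$.
\end{lemma}
\begin{proof}
View $\eta$ as a map $\Fr^*\omega=\omega^q\to\omega$. By the Woods Hole formula \cite[Ch.~3]{Tae}, the sum is the alternating trace of $\eta\circ\Fr^*$ on $H^*(Z,\omega)$. The groups $H^i(Z,\omega)$ are birational invariants \cite[Thm.~1]{CR}, so only $H^d(Z,\omega)=k$ contributes. Its generator $du/(u_1\cdots u_d)$ is sent to $\eta\,(du)^q/(u_1\cdots u_d)^q$, which has residue $\int\eta$.
\end{proof}

\subsection{The Hecke series and its Bernstein relation}\label{sub:series}

Let $\Lambda=A[z,t]^2$ and $g\in\SL_2(A[z,t,(t-z)^{-1}])$. Expanding in $z/t$ gives a loop $g^{\rm out}$ over $A[z]/z^N$ for every $N$. A trivialization of the line $\delta(g\Lambda)/\delta(\Lambda)$ lifts it to $\cG$. Expanding in $t/z$ gives $g^{\rm in}\in\bK(A[z^{\pm1}])$. For a $\cG$-module $M$ put
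\[ \langle g\rangle=g^{\rm out}\circ(g^{\rm in})^{-1}:M\longrightarrow(M\otimes A)((z)). \]
For $h\in\SL_2(A[z,t])$ both expansions agree, so $\langle gh\rangle=\langle g\rangle$ and $\langle hg\rangle=h\langle g\rangle h^{-1}$.

Consider the surface of chains of lattices $\Lambda\supset\Lambda_1\subset\Lambda'$ with quotients $Q_1,Q_2$ of length one at $t=z$. It is a $\mathbb P^1$-bundle over the line of $\Lambda_1$'s. The tangent lines of base and fibre are $Q_1^2$ and $Q_2^{-2}(dz)^{-1}$, while $\delta(\Lambda')/\delta(\Lambda)=Q_1/Q_2$. Hence
\begin{equation}\label{eq:canonical}
(\delta(\Lambda')/\delta(\Lambda))^\kappa\simeq\omega^{1-q}\otimes(dz)^{q-1}.
\end{equation}
The operators $\langle g\rangle$, with $\Lambda'=g\Lambda$, form a section of this bundle. Integrating along the fibres gives a section of $\cO(2q-2)$ on the base. In the two charts
\[ g_1=u^+(a+b(t-z))\,\alpha(t-z),\qquad g_2=u^+(a)\,u^-\!\left(\tfrac b{t-z}\right) \]
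it reads
\[ Y(a,z)=[b^{q-1}]\langle g_1\rangle=[b^{q-1}]\langle g_2\rangle=\sum_{j=0}^{2q-2}Y_j(z)a^j. \]
Here all trivializations are taken over $\F_q[a,b,z]$. They are unique up to $\F_q^\times$, so no constants intervene. The operator $Y_j$ has weight $2(j-q+1)$.

\begin{definition}
The \textbf{Hecke series} is the integral over the whole surface, $S(z)=Y_{q-1}(z):M\to M((z))$. The \textbf{Bernstein operator} is $U(z)=\varepsilon_0\varepsilon_1\,\alpha(t-z)^{\rm out}:M\to M[[z]]$.
\end{definition}

\begin{lemma}\label{lem:relations}
\begin{enumerate}
\item[(i)] For $n\in A[t]$, $p^i<q$ and $j=q-1-p^i$,
\[ u^+(n)Y_j(z)u^+(-n)=Y_j(z)-n(z)^{p^i}S(z)+n(z)^qY_{q+j}(z). \]
\item[(ii)] $Y_{2q-2}(z)=[b^{q-1}]\prod_{m\in\mathbb Z}u^+(bz^{-m-1}t^m)$.
\item[(iii)] If $v\in M_0$ has weight $\mu$, then
\begin{equation}\label{eq:bernstein}
(-z)^\mu S(z)v=U(z)\,\alpha(1-t/z)^{-1}v.
\end{equation}
\end{enumerate}
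\end{lemma}
\begin{proof}
In the first chart, $u^+(n)$ translates $(a,b)$ by $(n(z),n'(z))$. The degree in $b$ is at most $2q-2$, so the coefficient of $b^{q-1}$ is invariant under translation. Thus $u^+(n)Y(a,z)u^+(-n)=Y(a+n(z),z)$, and (i) follows from Lucas' theorem.

The coefficient $Y_{2q-2}$ is the value at $a=\infty$, hence the Weyl conjugate of $Y_0$. The second chart then gives (ii).

The unimodular substitution $a\mapsto a+bz$ shows that $S(z)=[a^{q-1}b^{q-1}]\langle u^+(a+bt)\alpha(t-z)\rangle$. Modulo $a^q,b^q$ the element $u^+(-a-bt)$ fixes $v$, and $\alpha(t-z)^{\rm in}=\alpha(-z)\alpha(1-t/z)$. This proves (iii).
\end{proof}

\subsection{The structure of modules with a nonzero eigenvalue}\label{sub:local}

\begin{lemma}\label{lem:free}
Let a commutative algebra $R$ act on $M$ by endomorphisms, and let $S(z)$ act by a unit $\varphi\in R((z))$. Then $M_j$ is free over $D_{j'}\otimes\dots\otimes D_{j-1}$ for all $j'<j$.
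\end{lemma}
\begin{proof}
Using $\alpha(t)$, we may assume $j'\ge0$. For $m\ge0$ put
\[ b_{i,m}=-[z^{mp^i}]\bigl(\varphi^{-1}Y_{q-1-p^i}\bigr),\qquad \beta_m=\prod_{p^i<q}b_{i,m}^{p-1}. \]
Let $n=\sum n_mt^m\in A[t]$ be infinitesimal. By \ref{lem:relations}(i), conjugation by $u^+(n)$ adds $n_m^{p^i}$ to $b_{i,m}$. Hence $\beta=\beta_{j'}\cdots\beta_{j-1}$ preserves $M_j$, and the coefficient of $(n_{j'}\cdots n_{j-1})^{q-1}$ in $u^+(n)\beta u^+(-n)$ is the identity. So the identity lies in the image of the integral acting on $\op{End}_k(M_j)$. By Higman's criterion $M_j$ is projective, hence free.
\end{proof}

For $0\ne\varphi\in k((z))$, let $\mathcal C_\varphi$ be the category of $\cG$-modules with $S(z)=\varphi$.

\begin{theorem}\label{thm:local}
Let $r=-\op{ord}\varphi$. For $M\in\mathcal C_\varphi$ let $P$ be the subspace of weight $r$ in $M_0$.
\begin{enumerate}
\item[(i)] For every $j$, multiplication is an isomorphism $D_{<2j}\otimes\alpha(t)^jP\simeq M_{2j}$.
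\item[(ii)] If $\mathcal C_\varphi\ne0$, then $M\mapsto P$ is an equivalence of $\mathcal C_\varphi$ with $k$-vector spaces.
\end{enumerate}
\end{theorem}
\begin{proof}
The pro-unipotent group $T^+=\alpha(1+tk[[t]])$ preserves each weight space of $M_0$. A nonzero one, of weight $\mu$, therefore contains a $T^+$-fixed vector $v\ne0$. By \eqref{eq:bernstein}, $z^\mu\varphi v$ has no pole. So $\mu\ge r$.

Let $J=M_0/D_{<0}^+M_0$. For $v\in M_0$, the vector $\alpha(t-z)^{\rm out}v$ is fixed by $u^+((t-z)^2n)$ for infinitesimal $n\in A[t]$. Since $1,t$ span a complement to the multiples of $(t-z)^2$, we get $U(z)M_0\subseteq M_0[[z]]$. The relation $U(z)u^+(n)=u^+((t-z)^2n)U(z)$ shows that $U(z)$ acts on $J[[z]]$. Similarly $T^+$ acts on $J$.

By Lemma \ref{lem:free}, $\varepsilon_0\varepsilon_1$ identifies the $D_0\otimes D_1$-coinvariants of $M_2$ with $M_0$. So $U(0)$ is bijective on $J$, and $U(z)$ is an automorphism of $J[[z]]$. For $0\ne v\in J$ of weight $\mu$, equation \eqref{eq:bernstein} gives
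\[ \alpha(1-t/z)^{-1}v=(-z)^\mu\varphi\,U(z)^{-1}v. \]
The left side is a polynomial in $z^{-1}$ with constant term $v$. The right side has order $\mu-r\ge0$. Hence $\mu=r$, and $v$ is fixed by all $\alpha(1-t/z)$, hence by $T^+$. Thus $P\simeq J$. The map in (i) for $j=0$ is surjective by the graded Nakayama lemma and injective by Lemma \ref{lem:free}. Applying $\alpha(t)^j$ proves (i).

We have also shown that $\alpha(A[[t]]^\times)$ acts on $P$ by scalars, and that
\begin{equation}\label{eq:U}
U(z)v=(-z)^r\varphi\,v\qquad(v\in P).
\end{equation}
For a subspace $P_0\subseteq P$ put $\fF(P_0)=\bigcup_jD_{<2j}\alpha(t)^jP_0$. The union is increasing, by \eqref{eq:U} at $z=0$. If $P=P_0\oplus P_1$, then $M=\fF(P_0)\oplus\fF(P_1)$.

We claim that $\fF(P_0)$ is a submodule. It is clearly stable under $\alpha(t)^{\pm1}$, under $\alpha(A[[t]]^\times)$, and under $u^+(n)$ for infinitesimal $n$.

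\emph{The torus.} For $v\in P_0$ let $v'$ be the component of $\alpha(t-z)^{\rm out}v$ in $\fF(P_1)[[z]]$. It has weight $r-2\kappa$, it is fixed by $u^+((t-z)^2n)$ for infinitesimal $n\in A[t]$, and $\varepsilon_0\varepsilon_1v'=0$ by \eqref{eq:U}. Its lowest coefficient therefore lies in $\alpha(t)P$ and is killed by $\varepsilon_0\varepsilon_1$, which is injective there. So $v'=0$.

Torus loops normalize the infinitesimal $u^+(n)$ and commute with each other up to scalars. Hence $\fF(P_0)$ is stable under $\alpha(1-z/t)$ for nilpotent $z$. If $A$ is a finite local $k$-algebra, then after a finite free extension of $A$ every unit of $A((t))$ is a product of such factors $1-z/t$, a power of $t$ and a unit of $A[[t]]$. So $\fF(P_0)\otimes A$ is stable under all torus loops.

\emph{The lower root group.} Let $c\in k((t))$. An element of $\fF(P_0)$ is a sum of coefficients of vectors $u^+(n)\alpha(t)^jv$, where $v\in P_0$ and $n=\sum_{j'\le m<2j}n_mt^m$ is universal infinitesimal. Here $j'$ can be kept fixed while $j$ increases. Up to a central factor,
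\[ u^-(c)u^+(n)=u^+\!\left(\tfrac n{1+cn}\right)\alpha(1+cn)^{-1}u^-\!\left(\tfrac c{1+cn}\right). \]
The pole order of $c/(1+cn)$ is bounded independently of $j$. So the last factor fixes $\alpha(t)^jv$ for large $j$, and the other two factors preserve $\fF(P_0)$.

\emph{The upper root group.} Let $\dot s\in\SL_2(\F_q)$ be the Weyl element. The two summands of $M=\dot s\fF(P_0)\oplus\dot s\fF(P_1)$ are stable under the torus and under $u^+$. So $P$ splits accordingly as $P_0'\oplus P_1'$, and $\fF(P_i')\subseteq\dot s\fF(P_i)$. These inclusions must be equalities. Thus $\dot s\fF(P_0)$ is stable under $u^-$, that is, $\fF(P_0)$ is stable under $u^+$. This proves the claim.

Apply the claim to $M\oplus M'$ and the graph of a linear map $P\to P'$. It shows that the map extends to a morphism $M\to M'$, which is unique by (i). Taking for $P_0$ a line gives an object with $\dim P=1$. This proves (ii).
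\end{proof}

\begin{definition}
If $\mathcal C_\varphi\ne0$, we call $\varphi$, or $\varphi\,(dz)^{q-1}$, a \textbf{parameter}. The simple object of $\mathcal C_\varphi$ is denoted by $\Pi(\varphi)$ and its restriction to $G$ by $\pi(\varphi)$.
\end{definition}

\subsection{Parameters and Frobenius splittings}\label{sub:split}

Let $C(\sum a_iz^i)=\sum a_{qi+q-1}z^i$ be the Cartier operator. The section $\psi\,(dz)^{1-q}$ is a Frobenius splitting if $C(\psi)=1$. We will need the next result with nilpotent coefficients.

\begin{prop}\label{prop:split}
Let a finite local commutative $k$-algebra $R$ act faithfully on a $\cG$-module $M$ by endomorphisms. If $S(z)$ acts by a unit $\varphi\in R((z))$, then $C(\varphi^{-1})=1$.
\end{prop}
\begin{proof}
The powers of the maximal ideal filter $M$ with quotients in $\mathcal C_{\bar\varphi}$, where $\bar\varphi$ is the reduction of $\varphi$. The functors $M\mapsto M_j$ are exact on the modules involved. Indeed, a fixed vector in a quotient lifts to $M_l$ for large $l$, and the obstruction to correcting the lift vanishes by Lemma \ref{lem:free}. So \ref{thm:local}(i) holds for $M$, with $r=-\op{ord}\bar\varphi$. In particular $R$ acts faithfully on $P$.

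Let $m,n<2j$ and $v\in\alpha(t)^jP$. Then $e_n^{(q)}v\in M_{2j}$, and we expand it in the monomial basis of $D_{<2j}$. Apply a large power of $\alpha(t)$, which does not change $m-n$. We may then assume that $m$, $n$ and all indices in this expansion are nonnegative.

Let $b=b_{0,m}$. It preserves $M_{2j}$ and lowers weights, so it kills $\alpha(t)^jP$. By \ref{lem:relations}(i) it acts on our monomials by $e_m^{(l)}\mapsto-e_m^{(l-1)}$. Hence the monomial $\varepsilon_m$ does not occur in $b\,e_n^{(q)}v$.

On the other hand, apply \ref{lem:relations}(i) to $u^+(ct^n)$ and compare coefficients of $c^q$. This gives
\[ b\,e_n^{(q)}v=[z^m]\bigl(z^{qn}\varphi^{-1}Y_{2q-2}(z)\bigr)v-\delta_{mn}\varepsilon_nv. \]
By \ref{lem:relations}(ii), the monomial $\varepsilon_m$ occurs in $Y_{2q-2}(z)v$ with coefficient $z^{-(m+1)(q-1)}v$. Therefore
\[ [z^{q(m-n)+q-1}]\,\varphi^{-1}=\delta_{mn} \]
on $P$, and hence in $R$.
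\end{proof}

\section{Drinfeld cusp forms}

\subsection{Drinfeld cusp forms and regular eigenvalues}\label{sub:forms}

Let $X/\F_q$ be a smooth, projective, geometrically connected curve of genus $g$. Fix a rational point $x$ and a uniformizer $t$ of its local field. Let $\Sigma\not\ni x$ be a finite set of rational points containing a point $\infty$. Fix integers $0\le r_y\le q-1$ for $y\in\Sigma$, with $r_\infty=q-1$. Put
\[ X^\circ=X-\Sigma-\{x\},\qquad w=\sum_{y\in\Sigma}r_y,\qquad \Delta=(q-1)x+\sum_{y\in\Sigma}r_yy. \]
Let $\cM$ be the stack of rank two bundles $E$ on $X$ with trivialized determinant. Adding a compatible trivialization $\iota$ of $E$ modulo $t^n$ gives $\cM_n$, and $\cM_\infty=\varprojlim\cM_n$. The loop group acts on $\cM_\infty$ by regluing at $x$.

Let $W(E)=\bigotimes_{y\in\Sigma}\op{Sym}^{r_y}(E_y)$. For rational $E$, we identify $\op{Sym}^{q-1}(E_\infty)$ with the functions of sum zero on the set of rational subsheaves $E_1\subset E$ of colength one at $\infty$.

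\begin{definition}
The space $\cA$ of \textbf{Drinfeld cusp forms} consists of the rules $(E,\iota)\mapsto f(E,\iota)\in W(E)\otimes k$ on $\cM_\infty(\F_q)$ which are compatible with isomorphisms, invariant under an open subgroup of $K$, and \emph{harmonic}: $\sum_{E\supset E_1}f(E,\iota)(E_1)=0$ for all $(E_1,\iota)$.
\end{definition}

These are the equivariant harmonic cocycles on the tree at $\infty$. For $\Sigma=\{\infty\}$ they correspond to the Drinfeld cusp forms of weight two and level a power of $x$ \cite{Tei}. The group $G$ acts smoothly on $\cA$.

For a closed point $y\in X^\circ$ put $(S_yf)(E)=\sum f(E')$, summed over the chains $E\supset E_1\subset E'$ of colength one at $y$. The $S_y$ generate the unramified Hecke algebra of $\SL_2$.

For $s\in H^0(X,\cO(2mx))$ let $s(x)$ denote the coefficient of $t^{-2m}$. Let $\mathcal S_m$ be the affine space of those $s$ with $s(y)=1$ for all $y\in\Sigma\cup\{x\}$. For $s\in\mathcal S_m$ put
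\[ (T_sf)(E,\iota)=\sum_{\gamma:E'\hookrightarrow E(mx),\ \det\gamma=s}W(\gamma)f(E',\iota'). \]
The sum is over subsheaves, and $\iota'$ is transported from $\iota$ by $\gamma/\sqrt s$, where $\sqrt s\in t^{-m}(1+t\F_q[[t]])$. One has $T_sT_{s'}=T_{ss'}$ and $T_s^2=\prod_yS_y^{\op{ord}_ys}$, because the number of submodules of a given length in a finite module over a discrete valuation ring is $1$ modulo $p$. The $S_y$ and $T_s$ generate a commutative algebra $\mathbb T$ which commutes with $G$.

For restricted $\sigma$ put $\cA_\sigma=(\cA\otimes\sigma)^K$. Its elements are rules $E\mapsto f(E)\in W(E)\otimes\sigma(E_x)$. The following is a form of Teitelbaum's cuspidality theorem.

\begin{lemma}\label{lem:norm}
For $f\in\cA_\sigma$ there are vectors $c(E)$, zero for almost all isomorphism classes $E$, with $f(E)=\sum_{a\in\op{Aut}E}a\,c(E)$. Moreover $\dim\cA_\sigma<\infty$.
\end{lemma}
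\begin{proof}
It suffices to show that $f(E)$ is a norm from a Sylow $p$-subgroup $N$ of $\op{Aut}E$. This group is unipotent and fixes an end of the tree at $\infty$. The vector $f(E)$ is given by its values on the $q$ edges at $E$ pointing away from this end. By harmonicity each value is, up to sign, the sum of the values on the descendants of that edge at distance $l$. For large $l$ the group $N$ permutes all these descendants freely. So $f(E)$ is the image of an invariant vector in a free $k[N]$-module, and is a norm.

Outside finitely many classes, $E$ has a nontrivial unipotent automorphism that is trivial at $\Sigma\cup\{x\}$. For such $E$ all norms vanish.
\end{proof}

Thus $\cA$ is admissible, and is the direct sum of its generalized eigenspaces $\cA_\lambda$, $\lambda:\mathbb T\to k$. We only consider $\lambda$ with $\cA_\lambda\ne0$, and put
\[ \cA[\lambda]=\{f\in\cA_\lambda: S_yf=\lambda(S_y)f\text{ for all }y\}. \]
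As $p$ is odd, every $T_s$ with $\lambda(T_s)\ne0$ also acts on $\cA[\lambda]$ by a scalar.

Let $\varphi$ be a section of $\omega_X^{q-1}$ on $X_k$, regular at $y$. Write $\varphi=h\eta^{q-1}$ with $\eta$ a generator of $\omega_X$ at $y$ defined over $\F_q$. Let $N_y(\varphi)$ be the product of the values of $h$ at the geometric points over $y$.

\begin{definition}\label{def:regular}
The system $\lambda$ is \textbf{regular} if the following hold.
\begin{enumerate}
\item[(\textbf{R1})] For some $m\ge2g$, the function $s\mapsto\lambda(T_s)$ on $\mathcal S_m$ is nonzero and its degree $d$ as a polynomial function satisfies $d>(q-1)(g-1)+w/2$.
\item[(\textbf{R2})] There is $0\ne\varphi\in H^0(X_k,\omega_X^{q-1}(\Delta))$, with all zeros of order $<q-1$, such that $\lambda(S_y)=N_y(\varphi)$ for all $y\in X^\circ$.
\end{enumerate}
We call $\varphi$ the \textbf{square Hasse invariant}, and write $\varphi_x$ for its expansion in $t$.
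\end{definition}

Note that $\varphi_x$ has a pole of order $0<r\le q-1$. We will see that $\varphi$ is unique (\ref{prop:rigid}), and that (R1) already implies its existence (\ref{rmk:exist}). So (R2) only restricts the orders of its zeros.

\subsection{Main examples of regular eigenvalues}\label{sub:ex}

\begin{example}[Universal elliptic curves]\label{ex:elliptic}
Let $p\ge5$ and $3\le N\mid q-1$. Let $X=X(N)$, with set of cusps $\Sigma\cup\{x\}$ and all $r_y=q-1$. The universal elliptic curve has split multiplicative reduction at the cusps. Its newform is a harmonic cocycle \cite[\S8]{GR}, and reduction modulo $p$ gives a system with $\lambda(S_y)=a_y^2$ and $\lambda(T_s)=\prod a_y^{\op{ord}_ys}$, where $a_y$ is the trace of Frobenius.

Let $h$ be the $\frac{q-1}{p-1}$-th power of the Hasse invariant, so that $a_y$ is congruent to the norm of $h$ at $y$. The Hasse invariant has simple zeros, and the Kodaira--Spencer map is an isomorphism \cite{KM}. So $\varphi=h^2$ satisfies (R2). By Weil reciprocity, $\lambda(T_s)$ is a constant multiple of $\prod_zs(z)^{\op{ord}_zh}$ on $\mathcal S_m$. For large $m$ this has degree $(q-1)(g-1)+(w+q-1)/2$, which gives (R1).

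Choose $t$ so that the curve over $F$ is the Tate curve with period $t^N$. Then $\varphi_x=(dt/t)^{q-1}$ for every $N$.
\end{example}

\begin{example}[The projective line]
Let $X=\mathbb P^1$ and $w<2(q-1)$. Then \emph{every} $\lambda$ is regular. Indeed, (R1) holds with $m=0$, and $\omega^{q-1}(\Delta)$ has degree $<q-1$.

Let $x=0$, $\Sigma=\{1,\infty\}$ and $r_1=q-1-r$, where $0<r\le q-1$. There is a form supported on the trivial bundle. Its value at the subsheaf given by the line through $v\in\F_q^2$ is $\ell(\iota^{-1}v)^r\,v^{r_1}$, for a fixed linear form $\ell$ on $\F_q^2$. It is harmonic because the $q$ trivial bundles containing $\cO\oplus\cO(-1)$ contribute equally. It generates a $K$-module with weights at most $r$. By \ref{lem:hecke} and \ref{prop:split}, the corresponding square Hasse invariant is
\[ \varphi=\frac{(dt)^{q-1}}{t^r(t-1)^{q-1-r}}. \]
\end{example}

\subsection{Theta functions}\label{sub:theta}

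We use the following standard facts \cite{DS,Fal,PR}. The stacks $\cM_n$ are smooth and irreducible, and over a quasi-compact open part of $\cM$ they are schemes for large $n$. A family of $\SL_2$-bundles is trivial away from any given point of $X$, \'etale locally on the base. Schubert varieties in affine Grassmannians of $\SL_2$ have $H^0(\cO)=k$ and $H^1(\cO)=0$. Finally, $\op{Pic}\cM$ is generated by $\delta=\det R\Gamma(X,E)^{-1}$, and $\op{Pic}(\cM\times\cM)=\mathbb Z^2$. Computing degrees on lines gives
\begin{equation}\label{eq:det}
\det R\op{Hom}(E',E(mx))\simeq\delta(E)^{-2}\delta(E')^{-2},\qquad\omega_\cM\simeq\delta^{-4}.
\end{equation}

\begin{definition}
Let $\cL=\delta^\kappa\otimes W$. The space of \textbf{theta functions} is the $\cG$-module
\[ \Theta=H^0(\cM_\infty,\cL)=\varinjlim H^0(\cM_n,\cL). \]
For a submodule $M\subseteq\Theta$ and restricted $\sigma$ we put $M_\sigma=(M\otimes\sigma)^\bK$.
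\end{definition}

The stack of pairs $E_1\subset E$ of colength one at $\infty$ has two $\mathbb P^1$-fibrations, forgetting $E_1$ or $E$. The bundle $\cL$ is the direct image of
\begin{equation}\label{eq:tilde}
\widetilde\cL=\delta^\kappa\otimes(E/E_1)^{q-1}\otimes\bigotimes_{y\ne\infty}\op{Sym}^{r_y}(E_y).
\end{equation}
On the fibres of both fibrations, $\widetilde\cL$ is a sum of copies of $\cO(q-1)$. A section of $\cO(q-1)$ has sum zero over $\mathbb P^1(\F_q)$. So evaluation at rational points is a $G$-equivariant map $\ev:\Theta\to\cA$.

By \eqref{eq:canonical}, we can integrate a theta function over the surface of chains $E\supset E_1\subset E'$ at a variable point of $X^\circ$. This defines
\[ S:\Theta\longrightarrow\Theta\otimes H^0(X_k^\circ,\omega_X^{q-1}). \]
Modifications at distinct points commute. Hence the coefficients of $S$ commute with $\cG$ and with each other.

\begin{lemma}\label{lem:hecke}
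\begin{enumerate}
\item[(i)] The expansion of $S$ at $x$ is $S(z)(dz)^{q-1}$. In particular $S$ preserves all submodules and commutes with all endomorphisms of $\Theta$.
\item[(ii)] $S$ has a pole of order at most $r_y$ at $y\in\Sigma$. On $\Theta_{L(a)}$ it has a pole of order at most $a$ at $x$.
\item[(iii)] The operators $S_y$ and $T_s$ lift along $\ev$ to endomorphisms of $\Theta$, the lift of $S_y$ being $N_y(S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $E'$ is the modification of $E$ by a matrix $h$ at $t=z$, then $(E',\iota)=(E,\iota)\cdot h^{\rm out}(h^{\rm in})^{-1}$. This proves (i).

Modulo $t$, the element $(g_1^{\rm in})^{-1}$ is $\alpha(-z)^{-1}$ times a matrix regular in $z$. On an $\SL_2$-module with weights at most $a$, it has a pole of order at most $a$. The same computation applies at the points of $\Sigma$, which proves (ii).

For $S_y$, apply Lemma \ref{lem:trace} to the product of the surfaces at the geometric points over $y$. For $T_s$, use the tower of $\mathbb P^1$-bundles of chains $E(mx)\supset\dots\supset E'$, with one step for each geometric zero of $s$. Grouping conjugate zeros defines it over $\F_q$. The computation giving \eqref{eq:canonical} shows that its bundle $\omega^{1-q}$ is $(\delta(E')/\delta(E))^\kappa$. This identification is unique up to a constant (see \ref{lem:H1}), so it is equivariant for the perfect group $\SL_2(k((t)))$. Each $E'$ comes from a number of rational chains congruent to $1$ modulo $p$. So Lemma \ref{lem:trace} applies again.
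\end{proof}

We denote the lifts by $S_y$ and $T_s$ as well.

\subsection{Some properties of the moduli of bundles}\label{sub:moduli}

\begin{lemma}\label{lem:H1}
For $n\ge1$, one has $H^0(\cM_n,\cO)=k$, and the map $H^1(\cM_n,\cO)\to H^1(\cM_{2n},\cO)$ is zero.
\end{lemma}
\begin{proof}
Any two $k$-points $E,E'$ of $\cM_n$ are related by an isomorphism $\xi$ on a Zariski neighbourhood of $x$ which preserves determinants and level structures. Then $(E,\op{id})$ and $(E',\xi)$ lie in a product of Schubert varieties at points other than $x$. This product maps to $\cM_n$, so functions on $\cM_n$ are constant.

A $\mathbb G_a$-torsor $\mathcal T$ on $\cM_n$ is trivial on such a product, uniquely up to a constant. So $\xi$ induces an isomorphism $\mathcal T_E\simeq\mathcal T_{E'}$. Enlarging the product shows that this is well defined and compatible with composition.

For the trivial bundle we obtain a homomorphism to $k$ from the congruence subgroup of level $n$ of $\SL_2(\cO_{X_k,x})$. The subgroup of level $2n$ lies in the group generated by the commutators $[\alpha(1+a),u^\pm(b)]$ and $[u^+(a),u^-(b)]$, where $a,b$ vanish to order $n$. It is therefore killed. So transport from the trivial bundle gives a well defined section of $\mathcal T$ on the $k$-points of $\cM_{2n}$.

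This section is regular. Indeed, \'etale locally on a smooth atlas the universal bundle is trivial away from $\infty$. Using elementary matrices, the trivialization can be matched with the level structure. The map to $\cM_{2n}$ then factors through a Schubert variety at $\infty$, on which the section is regular by construction.
\end{proof}

The group $(\bK/\bK_n)^\flat$ acts $\cO$-linearly on the vector bundle $\Fr_*\cL$ on $\cM_n$. In such statements we work over a quasi-compact open part of $\cM$ and take $n$ large. For a finite dimensional $\bK$-module $V$ put
\[ \cE_V=(\Fr_*\cL\otimes V)^{\bK^\flat}. \]
This sheaf is equivariant for $\bK/\bK^\flat\simeq\bK$, so it descends to $\cM$. We have
\[ H^0(\cM_\infty,\cE_V)=(\Theta\otimes V)^{\bK^\flat},\qquad H^0(\cM,\cE_\sigma)=\Theta_\sigma. \]

\begin{lemma}\label{lem:lines}
\begin{enumerate}
\item[(i)] The fibres of $\Fr_*\cL$ are projective $(\bK/\bK_n)^\flat$-modules. Hence $V\mapsto\cE_V$ is an exact functor to vector bundles.
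\item[(ii)] $\Theta_\sigma\otimes\cO$ is a subbundle of $\cE_\sigma$. In particular $\dim\Theta_\sigma<\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
The restriction $H^0(\mathbb P^1,\cO(q-1))\to k[u]/u^q$ is bijective at every point. So for both fibrations $\rho$ of \eqref{eq:tilde}, the adjunction map $\rho^*\Fr_*\rho_*\widetilde\cL\to\Fr_*\widetilde\cL$ is an isomorphism. Thus the fibres of $\Fr_*\cL$ at two points connected by a chain of lines at $\infty$ are isomorphic. The isomorphism respects the group action and the values of global sections. Every bundle is connected to every other by such a chain. So a nonzero element of $\Theta_\sigma$ vanishes nowhere, which proves (ii).

It also suffices to prove (i) at the trivial bundle. Add a trivialization of $E_\infty$ to the moduli problem. Then $(\bK/\bK_n)^\flat$ acts freely on the Frobenius neighbourhood of our point, since no infinitesimal automorphism is left. The sections of $\delta^\kappa\otimes\bigotimes_{y\ne\infty}\op{Sym}^{r_y}(E_y)$ on this neighbourhood therefore form a projective module $N$. The fibre in question is $(N\otimes\op{Sym}^{q-1})^{\SL_2^\flat}$. It is a direct summand of $N$, because $\op{Sym}^{q-1}$ is a summand of the regular representation of $\SL_2^\flat$.
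\end{proof}

\subsection{A Chevalley--Warning kernel}\label{sub:kernel}

Assume (R1). Let $\chi=4m+4-4g$ be the Euler characteristic of $\mathcal Hom(E',E(mx))$.

Choose a monomial complementary to a leading monomial of $s\mapsto\lambda(T_s)$. Multiply it by the factors $1-l^{q-1}$, where $l$ runs over independent affine equations for $\mathcal S_m$, including $s(x)-1$. We obtain a polynomial
\[ Q=\bigl(1-(s(x)-1)^{q-1}\bigr)Q_0\qquad\text{of degree}\qquad(q-1)(2m+1-g)-d \]
on $H^0(\cO(2mx))$. It vanishes at the rational points outside $\mathcal S_m$, and $\tau=\sum_sQ(s)T_s$ satisfies $\lambda(\tau)\ne0$.

For restricted $\sigma=L(a)$, consider the polynomial
\[ \beta(\gamma)=Q(\det\gamma)\,W(\gamma)\otimes\sigma((t^m\gamma)_x),\qquad\gamma\in\op{Hom}(E',E(mx)). \]
By (R1),
\begin{equation}\label{eq:degree}
\deg\beta\le2\deg Q+w+q-1<(q-1)(\chi+1).
\end{equation}
If $\op{Hom}(E',E(mx))$ has dimension $\chi$, let $\mathcal K(E,E')$ be the coefficient of $(\gamma_1\cdots\gamma_\chi)^{q-1}$ in $\beta$, for linear coordinates $\gamma_i$. Otherwise put $\mathcal K(E,E')=0$.

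By \eqref{eq:det}, $\mathcal K$ is a section of $(\cL\otimes\sigma)\boxtimes(\delta^\kappa\otimes W^*\otimes\sigma^*)$. It is regular on $\cM\times\cM$. To see this, present $R\op{Hom}$ locally by a map $(l_1,\dots,l_e)$ of vector bundles of ranks $\chi+e$ and $e$, by allowing auxiliary poles in $X^\circ$. Extend $\beta$ to the first bundle without raising its degree. Then $\mathcal K$ is the analogous coefficient of $\beta\prod l_i^{q-1}$.

By \eqref{eq:degree}, no other monomial of $\beta$ has all exponents positive multiples of $q-1$, or all exponents congruent to $-1$ modulo $q$. Hence
\begin{equation}\label{eq:CW}
\sum_{\gamma\text{ rational}}\beta(\gamma)=\mathcal K(E,E'),\qquad\int\beta\,(d\gamma)^{1-q}=\mathcal K(E,E').
\end{equation}
The first identity holds for all rational $E,E'$. The second holds at any base point, when the dimension is $\chi$. Both remain true if $Q$ is replaced by its homogeneous part $Q_{\rm top}$ of degree $((q-1)\chi-w-a)/2>0$.

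\begin{prop}\label{prop:kernel}
\begin{enumerate}
\item[(i)] $\tau(\cA_\sigma)\subseteq\ev(\Theta_\sigma)$ for every restricted $\sigma$.
\item[(ii)] There is a $\cG$-equivariant $\cO$-linear endomorphism $\tau^\flat$ of $\Fr_*\cL$ on $\cM_\infty$ such that, for every restricted $\sigma$, one has $\tau^\flat(\cE_\sigma)\subseteq\Theta_\sigma\otimes\cO$, and $\ev\circ\tau^\flat=\pm\tau\circ\ev$ on $\Theta_\sigma$.
\end{enumerate}
\end{prop}
\begin{proof}
The group $\op{Aut}E'$ acts freely on injective $\gamma$, and $Q(0)=0$. So Lemma \ref{lem:norm} and \eqref{eq:CW} give
\begin{equation}\label{eq:classical}
(\tau f)(E)=\sum_{E'}\sum_\gamma\beta(\gamma)c(E')=\sum_{E'}\mathcal K(E,E')c(E').
\end{equation}
The last sum is finite, which proves (i).

\emph{Construction of $\tau^\flat$.} Let $\mathcal Z\to\cM$ have as fibre over $E$ the pairs $(E',\gamma)$ with $\gamma:E'\hookrightarrow E(mx)$. This fibre is a $\mathbb G_m$-torsor over the projective scheme $Z$ of subsheaves with trivial determinant.

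The morphism is smooth. Indeed, its obstruction space is dual to the space of maps $\psi:E(mx)\to E'\otimes\omega_X$ for which $\psi\gamma$ is a scalar differential. If $\psi\ne0$, taking determinants gives $2m\le4g-4$, contrary to $m\ge2g$.

The map $Z\to|2mx|$ has connected fibres. Over a general divisor $D$, an open part of the fibre is $H^0(\cO_D)$. So $Z$ is geometrically rational.

By \eqref{eq:det}, $\omega_{\mathcal Z/\cM}^{1-q}=(\delta(E')/\delta(E))^\kappa$. Let $\mathcal Y\subset\mathcal Z$ be the smooth hypersurface $(\det\gamma)(x)=1$. Choose $s_0\in H^0(\cO(mx))$ with leading coefficient $1$. Integrating along the section $(E,s_0)$, put
\[ (\tau^\flat f)(E,\iota)=\int_{\mathcal Y}Q_0(\det\gamma)\,W(\gamma)f(E',\iota'). \]
This makes sense for local sections $f$. It is $\cO$-linear on $\Fr_*\cL$, since $(E',\iota')$ and $(E,\iota)$ have the same image under $\Fr$ on the Frobenius neighbourhood. The fibres of $\mathcal Y$ are proper over an affine space, with connected fibres, so $\mathcal Y$ has no nonconstant units. Equivariance follows as in \ref{lem:hecke}(iii).

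\emph{The image.} Let $f$ be a local section of $\cE_\sigma$. By \ref{lem:lines}(i), it is the integral over $(\bK/\bK_n)^\flat$ of a local section $c$ of $\cL\otimes\sigma$ on $\cM_n$. Integration over $\mathcal Y$ is integration over $\mathcal Z$ with the factor $(s(x)-1)^{q-1}$ inserted, and $(s(x)-1)^{q-1}Q_0=Q_0-Q$.

Work on the dense open set where $H^1(\mathcal End(E)(mx))=0$. There we may integrate first over $\gamma$ and then over $(E',\iota')$. The term $Q_0$ has too small a degree to contribute. By \eqref{eq:CW},
\begin{equation}\label{eq:flat}
\tau^\flat f=-\int_{\mathcal Z}\beta(\gamma)f(E')=-\int_{\cM_n}\mathcal K(E,E')\,c(E',\iota').
\end{equation}
Write $\mathcal K=\sum_i\theta_i\boxtimes\theta_i'$ with $\theta_i\in\Theta_\sigma$. The coefficient of $\theta_i$ in \eqref{eq:flat} is the Cartier operator applied to $-\theta_i'c$. So $\tau^\flat f$ lies in $\Theta_\sigma\otimes\cO$ on a dense open set, and therefore everywhere, by \ref{lem:lines}(ii).

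\emph{Evaluation.} Let $f\in\Theta_\sigma$ and let $E$ be rational. Replace $Q$ by $Q_{\rm top}$ in \eqref{eq:classical} and \eqref{eq:flat}. Then $\beta(\gamma)f(E')$ is a $\mathbb G_m$-invariant section of $\omega_{\mathcal Z}^{1-q}$, and it descends to a section $\eta$ of $\omega_Z^{1-q}$. We get $(\tau^\flat f)(E)=-\int\eta$ and $(\tau\ev f)(E)=-\sum_{Z(\F_q)}\eta$. Now apply Lemma \ref{lem:trace}.
\end{proof}

\begin{rmk}\label{rmk:exist}
Condition (R1) implies that $\lambda(S_y)=N_y(\varphi)$ for a nonzero section $\varphi$ of $\omega_X^{q-1}(\Delta)$. Indeed, by (i) the eigenvalues $\lambda(S_y)$ occur in some $\Theta_\sigma$. This space is finite dimensional, so they occur on an eigenvector of $S$. Let $\varphi$ be its eigenvalue, whose poles are bounded by \ref{lem:hecke}(ii).

To see that $\varphi\ne0$, add infinite level at $\infty$ and use the loop group there. The eigenvector gives a vector $v$ of highest weight $q-1$ for both simple affine roots. Now $U(0)$ is the product of two operators, one for each of these roots, consisting of the reflection followed by the $(q-1)$-th divided power. Each sends $v$ to $\pm v$. So $S(z)v\ne0$ by \eqref{eq:bernstein}.
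\end{rmk}

\subsection{Injectivity over the maximal compact subgroup}\label{sub:inj}

\begin{prop}\label{prop:inj}
There is a decomposition $\Theta=\Theta'\oplus\Theta''$ into submodules, with $\tau^\flat$ bijective on $\Theta'$ and locally nilpotent on $\Theta''$. The module $\Theta'$ is injective over $\bK^\flat$, and $(\Theta'\otimes\sigma)^{\bK^\flat}=\Theta'_\sigma$ for restricted $\sigma$. Each space $(\Theta')^{\bK_n}$ is finite dimensional.
\end{prop}
\begin{proof}
A simple $\bK$-module has the form $V=\sigma\otimes\Fr^*L(b)$. Then $\cE_V=\cE_\sigma\otimes L(b)(E_x)$, with $\tau^\flat$ acting on the first factor. By \ref{prop:kernel}(ii) and exactness, $\tau^\flat$ satisfies a polynomial equation with constant coefficients on every $\cE_V$. This gives the Fitting decomposition of each $\cE_V$, and that of $\Theta$.

The invertible part $\cE'_\sigma$ is $\Theta'_\sigma\otimes\cO$. So for simple $V$, the bundle $\cE'_V$ is trivial on $\cM_1$. By induction on the length and Lemma \ref{lem:H1}, every $\cE'_V$ is trivial on some $\cM_n$. Since functions on $\cM_\infty$ are constant, the functor
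\[ V\longmapsto H^0(\cM_\infty,\cE'_V)=(\Theta'\otimes V)^{\bK^\flat} \]
is exact, and its value on $\sigma$ is $\Theta'_\sigma$.

Embed $\sigma$ in an injective $\bK$-module, which is also injective over $\bK^\flat$. Exactness gives $H^1(\bK^\flat,\Theta'\otimes\sigma)=0$. So $\Theta'$ is injective. Its socle over $\bK^\flat$ is finite dimensional, which implies the last assertion.
\end{proof}

\begin{lemma}\label{lem:lang}
Let $M$ be a direct summand of $\Theta'$ with $M^\bK=0$. Then $M$ is an injective smooth representation of $K$, and $(M\otimes\sigma)^K=M_\sigma$ for restricted $\sigma$.
\end{lemma}
\begin{proof}
Fix $\sigma$ and put $\Psi(V)=(M\otimes\sigma\otimes V)^{\bK^\flat}$. Through $\bK/\bK^\flat\simeq\bK$, this is an exact endofunctor of $\bK$-modules.

Suppose that $V$ has weights at most $\mu$. The composition factors of $\sigma\otimes V$ are $L(a)\otimes\Fr^*L(b)$ with $a\le q-1$ and $a+qb\le q-1+\mu$. Such a factor contributes copies of $L(b)$ to $\Psi(V)$, and contributes nothing if $a=0$. Hence $\Psi(V)$ has weights at most $\max(\mu-1,0)$.

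Let $\Gamma$ be the coalgebra of functions on $\bK$, and $\Gamma_\mu$ its largest submodule with weights at most $\mu$. This is a subcoalgebra, and $\Gamma_0=k$ since root subgroups generate $\bK$. The Lang map identifies $\bK/K$ with $\bK$. Shapiro's lemma and injectivity over $\bK^\flat$ therefore give
\[ H^*(K,M\otimes\sigma)=H^*(\bK,M\otimes\sigma\otimes\Gamma)=HH^*(\Gamma,\Psi(\Gamma))=\varinjlim_\mu HH^*(\Gamma_\mu,\Psi(\Gamma_\mu)). \]
Here $\Psi$ is applied to left translation, right translation gives the second coaction, and $HH^*$ is Hochschild cohomology of coalgebras. The last equality is read off from the Hochschild complex.

Let $\mu\ge1$. Then $B=\Psi(\Gamma_\mu)$ is a $(\Gamma_{\mu-1},\Gamma_\mu)$-bicomodule. It is injective on the right, because $\Psi$ is exact. Resolve $B$ by sums of copies of $\Gamma_{\mu-1}\otimes\Gamma_\mu$. These are cofree on the right, hence acyclic for $HH^*(\Gamma_\mu,-)$.

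The resolution splits on the right. So it stays exact when we pass to the parts with right coaction through $\Gamma_{\mu-1}$. The result is an injective resolution of the $\Gamma_{\mu-1}$-bicomodule $\Psi(\Gamma_{\mu-1})$. Passing to these parts does not change $HH^0$ of any term, since the two coactions agree on $HH^0$. Thus
\[ HH^*(\Gamma_\mu,\Psi(\Gamma_\mu))=HH^*(\Gamma_{\mu-1},\Psi(\Gamma_{\mu-1}))=\dots=HH^*(k,\Psi(k)). \]
This is $M_\sigma$, concentrated in degree zero. Both assertions follow.
\end{proof}

\subsection{Rigidity of the square Hasse invariant}\label{sub:rigid}

From now on $\lambda$ is regular.

\begin{prop}\label{prop:rigid}
The section $\varphi$ is the only section of $\omega_X^{q-1}(\Delta)$ with norms $\lambda(S_y)$. If $f\in\Theta'$ satisfies $S_yf=\lambda(S_y)f$ for all $y$, then $Sf=f\otimes\varphi$.
\end{prop}
\begin{proof}
Let $\varphi'$ have the same norms. Fix a closed point, with geometric points $z_i=\Fr^i(z_0)$, $0\le i<e$. Let $a_i$ and $a_i'$ be the orders of vanishing of $\varphi$ and $\varphi'$ at $z_i$. Choose a function in $\F_q(X)$ whose value at this point generates $\F_{q^e}^\times$, and which equals $1$ at the other zeros of $\varphi\varphi'$ and the other points of $\Sigma\cup\{x\}$. Weil reciprocity for this function and $\varphi'/\varphi$ gives
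\[ \sum a_i'q^i\equiv\sum a_iq^i\pmod{q^e-1}. \]
Carrying digits cyclically lowers their sum, and $a_i<q-1$. So $\sum a_i'\ge\sum a_i$, with equality only if $a_i'=a_i$ for all $i$. The two divisors have the same degree, so they are equal. The constant $\varphi'/\varphi$ has all norms $1$, so it is $1$.

Now let $f\ne0$ be as in the statement. Let $R$ be the algebra of endomorphisms of the submodule generated by $f$ which is generated by the coefficients of $S$. It is finite by \ref{prop:inj}. Let $\widetilde\varphi$ be the section with coefficients in $R$ by which $S$ acts.

Every eigenspace of $R$ is a submodule of $\Theta'$, so it contains a restricted simple $\bK$-module. By \ref{lem:hecke}(ii), every eigenvalue of $\widetilde\varphi$ is a section of $\omega_X^{q-1}(\Delta)$, and so it equals $\varphi$. Thus $R$ is local, and $C(\widetilde\varphi_x^{-1})=1$ by Proposition \ref{prop:split}.

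Suppose $R\ne k$. Then $R$ has a quotient $k[\epsilon]/\epsilon^2$, in which $\widetilde\varphi=\varphi(1+\epsilon u)$ with $0\ne u\in k(X)$. Equality of norms says that the values of $u$ over almost every closed point have sum zero. Expand $u$ in a basis of $k$ over $\F_q$, and apply Chebotarev's theorem to the Artin--Schreier equation of each component. This gives $u=\Fr^*h-h$ with $h\in k(X)$.

Away from $x$, the poles of $u$ have order $<q-1$, by (R2) and \ref{lem:hecke}(ii). So $h$ has no pole away from $x$. At $x$ we have $C(\varphi_x^{-1})=1$ and $C(u\varphi_x^{-1})=0$, whence
\[ h=C(h\varphi_x^{-1}). \]
If $h$ had a pole of order $a\ge1$ at $x$, this would require $-qa+q-1\ge r-a$. That is impossible since $r>0$. So $h$ is constant and $u=0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:ev}
Let $M\subseteq\Theta$ be a submodule on which the $S_y$ act locally finitely. Suppose that $S$ acts on all their common eigenvectors in $M$ by one section $\varphi\ne0$. Then $\ev$ is injective on $M$.
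\end{lemma}
\begin{proof}
Suppose the kernel is nonzero, and let $I$ be the span of the lowest weight components of its elements. Then $I$ is stable under $\alpha(t)^{\pm1}$ and the $S_y$. It is also stable under every $D_j$. Indeed, for $l<q$, a linear combination of the $u^+(ct^j)$, $c\in\F_q$, equals $e_j^{(l)}$ up to terms of higher weight.

The constant torus fixes the point $b_0\in\cM_\infty$ given by the trivial bundle. So evaluation at $b_0$ respects weights, and therefore kills $I$.

The space $I$ contains a common eigenvector of the $S_y$. So it meets the submodule $M'\in\mathcal C_{\varphi_x}$ on which $S=\varphi$. By \ref{thm:local}(i), multiplying a nonzero vector of $I\cap M'$ by a suitable monomial gives a nonzero vector $\varepsilon_{2i}\cdots\varepsilon_{2j-1}\alpha(t)^jv$ with $v\in P$. By \eqref{eq:U}, this is a multiple of $\alpha(t)^iv$. Hence $I$ contains the submodule $\fF(kv)$.

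All elements of this submodule vanish at $b_0$. Since $\cG(k)$ is transitive on $\cM_\infty(k)$, they vanish identically, a contradiction.
\end{proof}

\subsection{The structure of Hecke eigenspaces}\label{sub:main}

\begin{theorem}\label{thm:main}
Let $\lambda$ be a regular system of eigenvalues, with square Hasse invariant $\varphi$.
\begin{enumerate}
\item[(i)] The action of $G$ on $\cA_\lambda$ extends to a $\cG$-module structure commuting with the $S_y$.
\item[(ii)] The expansion $\varphi_x$ is a parameter. In particular $C(\varphi_x^{-1})=1$.
\item[(iii)] There is an isomorphism of $G$-representations
\[ \cA[\lambda]\simeq\pi(\varphi_x)^{\oplus n},\qquad1\le n<\infty. \]
In particular $\pi(\varphi_x)$ is admissible.
\end{enumerate}
Thus, up to multiplicity, $\cA[\lambda]$ and its pro-$p$-Iwahori Hecke module depend only on $\varphi_x$.
\end{theorem}
\begin{proof}
Choose a polynomial in the $S_y$ and $T_s$ that acts on the finite dimensional space $\bigoplus_\sigma\cA_\sigma$ as the projector onto the $\lambda$-part. Lift it to an endomorphism of $\Theta$ by \ref{lem:hecke}(iii). Composing with the inclusion of $\Theta'$ and the projection onto it gives an endomorphism $e$ of $\Theta'$. Let $M$ be the direct summand of $\Theta'$ on which $e$ is bijective and all $S_y-\lambda(S_y)$ are locally nilpotent. It exists by \ref{lem:hecke}(i) and the finiteness in \ref{prop:inj}.

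The map $\ev:\Theta_\sigma\to\cA_\sigma$ intertwines the $S_y$, the $T_s$, and $\tau^\flat$ with $\pm\tau$. Its image contains the $\lambda$-part, by \ref{prop:kernel}(i) and $\lambda(\tau)\ne0$. So it maps $M_\sigma$ onto $(\cA_\lambda\otimes\sigma)^K$. By \ref{prop:rigid} and \ref{lem:ev} it is injective on $M$. Hence
\begin{equation}\label{eq:socle}
M_\sigma\simeq(\cA_\lambda\otimes\sigma)^K\qquad\text{for every restricted }\sigma.
\end{equation}

If $M^\bK$ were nonzero, it would contain a common eigenvector of the $S_y$. Then $\varphi_x$ would have no pole, by \ref{prop:rigid} and \ref{lem:hecke}(ii), contrary to (R2). So Lemma \ref{lem:lang} applies to $M$.

Consider the composite of $\ev:M\to\cA$ with the projection to $\cA_\lambda$. It commutes with $G$ and the $S_y$. By \ref{lem:lang} and \eqref{eq:socle} it is bijective on $K$-socles, so it is injective. Since $M$ is injective over $K$, its image has a $K$-stable complement. This complement has zero socle, so it is zero. Thus $M\simeq\cA_\lambda$, which proves (i).

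By Proposition \ref{prop:rigid}, this isomorphism identifies $\cA[\lambda]$ with the submodule of $M$ on which $S=\varphi$. By \ref{lem:hecke}(i), that submodule is a nonzero object of $\mathcal C_{\varphi_x}$. Now (ii) follows from Proposition \ref{prop:split}, and (iii) from Theorem \ref{thm:local}. The multiplicity is finite because $\cA$ is admissible.
\end{proof}

\begin{rmk}\label{rmk:unram}
Lemma \ref{lem:ev} does not use regularity. For every nonzero eigenvalue $\varphi$ of $S$ on $\Theta$, it embeds $\pi(\varphi_x)$ in the subspace of $\cA$ on which $S_y=N_y(\varphi)$.

In Example \ref{ex:elliptic}, the theorem provides a theta function with eigenvalue $\varphi=h^2$ and weight $\op{Sym}^{q-1}$ at every cusp. We may then take for $\Sigma$ the set of all cusps, and for $x$ any other rational point. So $\pi(\varphi_x)$ exists, is admissible and is automorphic at rational points of good reduction as well, including the supersingular ones. We have not shown that its copies fill the eigenspace at these points.
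\end{rmk}

\end{document}
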